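\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\Qex}{Q^{\mathrm{ex}}}
\newcommand{\Qreg}{Q^{\mathrm{reg}}}
\newcommand{\Qnear}{Q^{\mathrm{near}}}
\newcommand{\Qfar}{Q^{\mathrm{far}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Stability of vacuum in the whole dispersive range]{Stability of vacuum for the non-cutoff Boltzmann equation in the whole dispersive range}
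\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Boltzmann equation without angular cutoff on $\R^3\times\R^3$, for every $s\in(0,1)$ and every $\gamma>-2$, with no upper bound on $\gamma$. We show that small data with two bounded derivatives, polynomial decay in velocity and spatial decay of order $m>1+2s$ give a unique global classical solution, which scatters to free transport. With no hypothesis on derivatives we obtain a global weak solution that scatters weakly. Both thresholds are sharp: for $\gamma\le-2$, and for $m=1+2s$, there are arbitrarily small smooth solutions that leave the free flow by an amount comparable to their size.

This extends a theorem of Chaturvedi, which requires $0<\gamma+2s<2$, ten derivatives and Gaussian decay. We replace energy estimates by a maximum principle for the solution and its Hessian.
\end{abstract}

\maketitle

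\section{Introduction}\label{s.intro}

This paper concerns small solutions of the Boltzmann equation
\begin{equation}\label{e.boltz}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0,x,v)=\fin(x,v)\ge0,
\end{equation}
where $t\ge0$ and $x,v\in\R^3$. The collision operator is
\[
Q(F,h)(v)=\int_{\R^3}\int_{\Sp}B(v-v_*,\sigma)\,[F(v_*')h(v')-F(v_*)h(v)]\dd\sigma\dd v_*,
\]
with $v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma$ and $v_*'=v+v_*-v'$. The integral is a principal value; see \eqref{e.Q}.

\smallskip\noindent\textbf{Assumptions on the kernel.} Put $u=v-v_*$ and $\cos\theta=\sigma\cdot u/|u|$. We take $B=|u|^\gamma b(\cos\theta)$ with $\gamma>-3$. The function $b$ is measurable, vanishes for $\theta>\pi/2$ (the usual symmetrization), and satisfies
\[
c_b\,\theta^{-1-2s}\le\sin\theta\,b(\cos\theta)\le c_b^{-1}\theta^{-1-2s},\qquad 0<\theta\le\tfrac\pi2,
\]
for some $s\in(0,1)$ and $c_b>0$.

\smallskip
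The \emph{profile} of $f$ is $f^\sharp(t,y,v)=f(t,y+tv,v)$. It is constant in time for free transport. We write $\jap{\cdot}=(1+|\cdot|^2)^{1/2}$. An \emph{$m$-envelope} is a function
\[
\omega(x)=\int_{\R^3}\jap{x-x_0}^{-m}\dd\mu(x_0),\qquad\text{$\mu$ a probability measure on $\R^3$.}
\]
The basic example is $\jap x^{-m}$. Other choices of $\mu$ allow many clouds of gas, placed anywhere.

Below, $q$ is a large number that depends only on $\gamma$, $s$ and $c_b$; it is defined in Section~\ref{s.notation}. A \emph{classical solution} is a nonnegative $C^1$ function that satisfies \eqref{e.boltz} pointwise and for which $\jap v^q(|f|+|\nabla^2_{x,v}f|)$ is essentially bounded on compact time intervals. Our main result is the following.

\begin{theorem}\label{t.main}
Let $s\in(0,1)$ and $\gamma>-2$. Let $1+2s<m<\min\{3,2+2s\}$ with $m\ne3+\gamma+2s$, and put $\kappa=\min\{m-1-2s,\,2+\gamma\}$. There are $\eps_0,C>0$, depending only on $\gamma,s,c_b,m$, with the following property. Let $\omega$ be an $m$-envelope, let $0<\eps\le A$ satisfy $\eps^{1-s}A^s\le\eps_0$, and let $\fin\in W^{2,\infty}(\R^6)$ satisfy
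\begin{equation}\label{e.data}
0\le\fin\le\eps\,\omega(x)\jap v^{-2q},\qquad|\nabla^2_{x,v}\fin|\le A\,\omega(x)\jap v^{-2q}.
\end{equation}
Then \eqref{e.boltz} has a unique global classical solution. For all $t\ge0$ it satisfies
\[
f^\sharp\le C\eps\,\omega(y)\jap v^{-q},\qquad|\nabla^2_{y,v}f^\sharp|\le CA\,\omega(y)\jap v^{-q},
\]
and there is a function $f_\infty$ such that
\begin{equation}\label{e.scatter}
|f^\sharp(t,y,v)-f_\infty(y,v)|\le C\eps^{2-s}A^s(1+t)^{-\kappa}\,\omega(y)\jap v^{-q}.
\end{equation}
If moreover $\jap v^p|\nabla^k\fin|/\omega$ is bounded for all $k$ and $p$, then $f\in C^\infty$, and each of the functions $\jap v^p|\nabla^k_{y,v}f^\sharp|/\omega$ is bounded uniformly in time.
\end{theorem}

The conditions on $m$ other than $m>1+2s$ exclude no data, because $m$ can always be lowered. Given any bound $A$ on the Hessian, only $\eps$ has to be small. For existence alone no derivative is needed.

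\begin{theorem}\label{t.weak}
Let $s,\gamma,m,\kappa,\omega$ be as in Theorem~\ref{t.main}. Let $\fin$ be measurable with $0\le\fin\le\eps\,\omega(x)\jap v^{-2q}$, where $\eps\le\eps_0(\gamma,s,c_b,m)$. Then \eqref{e.boltz} has a global weak solution, in the sense of \eqref{e.weak}, with $0\le f^\sharp\le C\eps\,\omega(y)\jap v^{-q}$. There is a bounded function $f_\infty$ such that, for every $\varphi\in C_c^\infty(\R^6)$,
\[
\Big|\int(f^\sharp(t)-f_\infty)\varphi\dd y\dd v\Big|\le C_\varphi\,\eps^2(1+t)^{-\kappa}.
\]
\end{theorem}

For data $\eps f_0$ with $f_0$ fixed, \eqref{e.scatter} shows that the profile stays within $O(\eps^2)$ of $\eps f_0$ for all time. This fails at both thresholds.

\begin{theorem}\label{t.sharp}
Let $s\in(0,1)$, and assume one of the following.
\begin{enumerate}
\item[(a)] $-3<\gamma\le-2$, and $0\le f_0\in C_c^\infty(\R^6)$ vanishes at $(0,0)$ and is positive on the set $\{1\le|x|\le3,\ |v|\le1\}$.
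\item[(b)] $\gamma>-2$ and $f_0=\jap x^{-1-2s}e^{-|v|^2}$.
\end{enumerate}
Then there is $c>0$ such that, for all small $\eps>0$, the classical solution with datum $\eps f_0$ exists up to a time $t_\eps$ at which
\[
|f^\sharp(t_\eps,0,0)-\eps f_0(0,0)|\ge c\,\eps .
\]
One has $t_\eps\approx\eps^{1/(2+\gamma)}$ if $\gamma<-2$, and $\log t_\eps\approx1/\eps$ otherwise.
\end{theorem}

\begin{remark}\label{r.compare}
The data in Chaturvedi's theorem \cite[Theorem~1.1]{Ch21} satisfy \eqref{e.data}. His hypothesis is
\[
\sum_{j\le10}\norm{\jap{x-v}^2\nabla^j(e^{2d_0\jap v^2}\fin)}_{L^2_{x,v}}^2\le\eps^2 .
\]
Let $c_i$ be the supremum of $\jap v^{2q}(|\fin|+|\nabla^2\fin|)$ over all $v$ and all $x$ in the unit cube centered at $i\in\mathbb Z^3$. The embedding $H^4\subset L^\infty$ in six variables and the Cauchy--Schwarz inequality give
\[
\sum_ic_i\lesssim\Big(\sum_i\jap i^{-4}\Big)^{1/2}\sum_{j\le6}\norm{\jap x^2\jap v^{2q}\nabla^j\fin}_{L^2_{x,v}}\le C(d_0)\,\eps .
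\]
Now let $\mu$ give the point $i$ a mass proportional to $c_i$. We do not propagate the Gaussian weight, but in the range of \cite{Ch21} the two solutions agree by uniqueness.
\end{remark}

\begin{remark}
For $\gamma\le-2$ we do not decide whether small solutions are global. We prove existence up to the time scale $t_\eps$ (Theorem~\ref{t.life}), and that free transport stops being a good approximation on that scale. We also do not claim uniqueness in Theorem~\ref{t.weak}, and we have not optimized $q$.
\end{remark}

\subsection{Related works}
\begin{enumerate}
\item \textbf{Stability of vacuum.} With angular cutoff the theory goes back to Illner--Shinbrot \cite{IS84}; see also \cite{BT85,BGGL16}. For the Landau equation, Luk \cite{Luk19} treated $-2<\gamma<0$ and Chaturvedi \cite{Ch22} treated hard potentials. For \eqref{e.boltz}, Chaturvedi \cite{Ch21} proved global existence and uniqueness when $0<\gamma+2s<2$. That theorem is our starting point.

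He and Li \cite{HL23} proved stability and scattering near traveling Maxwellians for $-2<\gamma<0$. They singled out $\gamma=-2$ as the boundary of the weak collision regime, and they point out that their method also applies to the vacuum. Their data have five derivatives in $L^2$ and decay at a high polynomial rate in both $x$ and $v$. For such data the range $-2<\gamma<0$ should be credited to them. We know of no earlier global result near vacuum for \eqref{e.boltz} when $\gamma+2s\ge2$, or with polynomial velocity decay when $\gamma\ge0$. For no value of $\gamma$ do we know of one under regularity or spatial decay assumptions as weak as those above.

\item \textbf{The range $\gamma\le-2$.} For the Landau equation, Chaturvedi and Luk \cite{CL26} proved linear stability of traveling Maxwellians with very soft potentials. X.~Li \cite{Li26} constructed global solutions near vacuum for a class of data that are analytic in $v$ and Gaussian in $x$, and showed that they thermalize and move away from the free flow. Theorem~\ref{t.sharp}(a) is a much more elementary, finite-time counterpart for the Boltzmann equation.

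\item \textbf{Local existence.} For $\gamma<0$ and polynomial decay, see Henderson--Snelson--Tarfulea \cite{HST20,HST22} and Henderson--Wang \cite{HW21}. In particular, \cite{HST22} constructs local solutions from bounded data, and \cite{HW21} handles $C^1$ data when $s<\frac12$. For $\gamma\ge0$, Li--Li--Xu \cite{LLX26} prove local well-posedness with polynomial decay when the mass density is bounded below. Theorem~\ref{t.life} with $m=0$ gives local well-posedness in weighted $W^{2,\infty}$ for all $\gamma>-3$ and $s\in(0,1)$, with no lower bound.

\item \textbf{Barrier arguments.} We use Silvestre's integro-differential form of $Q$ \cite{Sil16}. Imbert--Mouhot--Silvestre \cite{IMS20} obtained decay in $v$ by playing the good part of $Q$ against its bad part at a contact point. Estimates for the barrier $\jap v^{-p}$ that need no lower bound on the mass are due to Henderson--Snelson--Tarfulea \cite{HST22} for soft potentials, and to Golding--Henderson--Silvestre \cite{GHS26} in a setting that includes hard potentials. Lemma~\ref{l.barrier} is an estimate of this type. Its new feature is a spatial weight that captures dispersion.
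\end{enumerate}

\subsection{Proof strategy}
\begin{enumerate}
\item \textbf{The two collision rates.} Suppose that $f^\sharp\approx\eps\jap y^{-m}\jap v^{-q}$. At a fixed point $x$, the function $f$ then has a peak of width $1/t$ in $v$, on a background of height $\eps t^{-m}$. Collisions within the peak occur at the rate $\eps t^{-3-\gamma}$. The background diffuses the peak at the rate $\eps t^{2s-m}$. Both rates are integrable exactly when $\gamma>-2$ and $m>1+2s$.

\item \textbf{A maximum principle.} We bound $f$ and the Hessian of its profile by weights that are constant along free trajectories. The weighted norms grow at most at the sum of the two rates. Derivatives of the profile correspond to the commuting fields $\nabla_x$ and $t\nabla_x+\nabla_v$, which were used in \cite{Sm16,Luk19,Ch21,HL23}.

\item \textbf{Approximation.} The estimates are proved uniformly for a sequence of integrable kernels, so no local existence theorem for \eqref{e.boltz} is needed.
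\end{enumerate}

\subsection{Paper organization}
Section~\ref{s.notation} fixes the notation and Section~\ref{s.difficulties} describes the main difficulties. Sections~\ref{s.setup} and~\ref{s.carleman} set up the truncated equation and split the collision operator. Section~\ref{s.est} contains the kernel estimates. Section~\ref{s.local} solves the truncated equation and Section~\ref{s.put} removes the truncation. The three theorems are proved in Section~\ref{s.proofs}.

\section{Notations and spaces}\label{s.notation}

\noindent\textbf{Standing assumptions.} In Sections~\ref{s.notation}--\ref{s.put} we allow any $\gamma>-3$ and any $m$ with
\begin{equation}\label{e.m}
0\le m<\min\{3,2+2s\},\qquad m\ne3+\gamma+2s .
\end{equation}
We fix an $m$-envelope $\omega$ with measure $\mu$, and a parameter $\delta\in(0,1]$.

\smallskip\noindent\textbf{Constants.} Let $\gamma_+=\max\{\gamma,0\}$ and
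\[
\alpha=\gamma_++2,\qquad D=\frac\alpha{1-s},\qquad L=2+\frac\alpha{2s},\qquad J=\alpha+3L+2 .
\]
A number $P\ge3\alpha+4$, depending only on $\gamma,s,c_b$, is chosen in Lemma~\ref{l.barrier}. We then set $q=P+2D+3L$. The constant in $X\lesssim Y$ may depend on $\gamma,s,c_b,m$ and on the indices $k,p$ below. The constant in $X\lesssim_0Y$ depends only on $\gamma,s,c_b$. Unless we say so, no constant depends on $t,x,v,\mu,\delta$ or on the truncation parameter $n$.

\smallskip\noindent\textbf{Scales.} We write $T=1+t$, $\tau=T/\delta$, $R=\jap v$, and
\[
\lambda(t)=T^{2s-m}+T^{-3-\gamma},\qquad\lambda_\delta=\delta^{-2s}\lambda,\qquad\Lambda(t)=\int_0^t\lambda(t')\dd t' .
\]
We use two lengths in velocity, $\ell=\min\{R,R^L/T\}$ and $r=R^{-D/2}/(2\tau)$. They satisfy
\begin{equation}\label{e.scales}
\begin{gathered}
r\le\frac1{2T}\le\frac\ell2,\qquad (R/\ell)^{2s}\le1+T^{2s}R^{-\alpha},\\
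\tau^2r^{2-2s}\approx\tau^{2s}R^{-\alpha},\qquad r^{-2s}\approx\tau^{2s}R^{D-\alpha}.
\end{gathered}
\end{equation}

\smallskip\noindent\textbf{Weights.} Define
\[
a(y,v)=(\jap v^{2L}+|y|^2)^{1/2},\qquad\Omega(t,x,v)=\int a(x-tv-x_0,v)^{-m}\dd\mu(x_0),\qquad g_p=\jap v^{-p}\,\Omega .
\]
We usually display only the velocity argument. The profile $g_p^\sharp$ does not depend on $t$, and it changes by a bounded factor on unit balls of $\R^6$. Since $\jap y\le a\le\jap v^L\jap y$,
\begin{equation}\label{e.omega}
\jap v^{-3L}\omega(x-tv)\le\Omega\le\omega(x-tv)\le1 .
\end{equation}
If $|z|\le\ell/2$, then $\jap{v+z}\approx R$ and $|tz|\le R^L/2$. Differentiation therefore gives
\begin{equation}\label{e.local}
|\nabla_v^jg_p(v+z)|\lesssim\ell^{-j}g_p(v)\qquad\text{for }|z|\le\ell/2,\ j=0,1,2 .
\end{equation}

\smallskip\noindent\textbf{Vector fields and norms.} Let $Z=\delta\,(\nabla_x,\ t\nabla_x+\nabla_v)$. Then $(Zh)^\sharp=\delta\nabla_{y,v}h^\sharp$ and $|\nabla_v^jh|\lesssim\tau^j|Z^jh|$. Here $Z^jh$ is the tensor of all derivatives of order $j$, with its Euclidean norm. At a given time we put
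\[
\norm h_p=\operatorname*{ess\,sup}_{x,v}\frac{|h|}{g_p},\qquad E_{k,p}[h]=\norm h_{p+kD}+\norm{Z^kh}_p .
\]

\begin{lemma}\label{l.interp}
For $0\le j\le k$ we have $\norm{Z^jh}_{p+(k-j)D}\lesssim E_{k,p}[h]$. If $f\ge0$, then
\begin{equation}\label{e.glaeser}
|Zf|^2\lesssim(\norm f_P+\norm{Z^2f}_P)\,g_P\,f .
\end{equation}
\end{lemma}

\begin{proof}
On a ball of radius $\rho$ one has $\rho^j|\nabla^jh^\sharp|\lesssim\sup|h^\sharp|+\rho^k\sup|\nabla^kh^\sharp|$. The choice $\rho=\delta R^{-D}$ gives the first claim. The second is Glaeser's inequality \cite{Gl63}. Let $M=\norm f_P+\norm{Z^2f}_P$. Taylor's formula gives $0\le f-\eta|Zf|+C\eta^2Mg_P$ for $0\le\eta\le1$. Take $\eta^2=f/(Mg_P)$ where $f>0$, and note that $Zf=0$ where $f=0$.
\end{proof}

\section{Technical difficulties}\label{s.difficulties}
\begin{enumerate}
\item \textbf{The spatial weight.} The barrier has tall, narrow peaks in $v$, and a collision can jump onto one of them. We write $Q(f,\cdot)$ as a superposition of operators of order $2s$ that act on planes. On a plane, such an operator preserves decay of order $m\le2+2s$ (Lemma~\ref{l.plane}). This leaves room above the threshold $1+2s$.

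\item \textbf{Loss of velocity moments.} Crude bounds for $Q$ lose up to $\alpha$ powers of $\jap v$, and a Gaussian weight as in \cite{Ch21} can only absorb two. For large $p$, the terms that lose moments are dominated by a negative term proportional to the same local mass. The spatial weight would spoil this comparison, so we spread it over the scale $\jap v^L$. Then either the spatial weight is almost flat, or $\jap v^\alpha\le T^{2s}$ and the loss is affordable. The remaining losses are absorbed by giving lower derivatives more decay, an idea taken from \cite{Ch19}.

\item \textbf{The penultimate order.} For $s>\frac12$, the term $Q(Zf,Z^{k-1}f)$ has order higher than $k$. In \cite{HST20,Ch21} it is integrated by parts in $L^2$. We absorb it pointwise into the dissipation of $Z^kf$. The dissipation vanishes where $f$ does, but by \eqref{e.glaeser} so does the coefficient $Zf$. This is a nonlocal version of Ole\u{\i}nik's argument for degenerate parabolic equations \cite{OR73}; see \cite{CDV22} for Bernstein's technique in other nonlocal settings.
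\end{enumerate}

\section{Set-up for the pointwise estimates}\label{s.setup}

For $1\le n\le\infty$ let $Q_n$ be the collision operator with kernel $B_n=\Phi_n(|u|)\,b_n(\cos\theta)$, where
\[
\Phi_n(\rho)=\rho^\gamma(1+\rho/n)^{-J},\qquad b_n(\cos\theta)=b(\cos\theta)\Big(1+\frac1{n\theta}\Big)^{-1-2s}.
\]
Then $B_n\uparrow B_\infty=B$. Uniformly in $n$,
\[
|\rho\,\Phi_n'(\rho)|\lesssim_0\Phi_n(\rho),\qquad\sin\theta\,b_n(\cos\theta)\approx_0(\theta+1/n)^{-1-2s}.
\]
For $n<\infty$, the choice of $J$ makes $\jap u^{3L}B_n$ integrable on $\R^3\times\Sp$. The collision frequency $\nu_F=\int\!\!\int B_nF(v_*)\dd\sigma\dd v_*$ is then bounded when $F$ is. The truncated equation is
\begin{equation}\label{e.trunc}
\partial_tf+v\cdot\nabla_xf=Q_n(f,f).
\end{equation}
The fields $Z$ commute with the left side. They obey the Leibniz rule on the right side, because $Q_n$ commutes with translations in $x$ and $v$. Thus, for $k\ge2$, the tensor $H=Z^kf$ satisfies
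\begin{equation}\label{e.diff}
(\partial_t+v\cdot\nabla_x)H=Q_n(f,H)+Q_n(H,f)+\sum_{j=1}^{k-1}\mathcal Q_j .
\end{equation}
Each component of $\mathcal Q_j$ is a sum of $\binom kj$ components of $Q_n(Z^jf,Z^{k-j}f)$.

The next lemma is a form of the maximum principle that needs no contact point.

\begin{lemma}\label{l.max}
Let $H$ be continuous and tensor valued, with $H^\sharp$ of class $C^1$ in $t$ and $N(t)=\norm{H(t)}_p$ bounded on $[0,t_1]$. Suppose that, wherever $H\ne0$,
\[
\frac H{|H|}\cdot(\partial_t+v\cdot\nabla_x)H\le\beta(t)\,g_p+K_0\,(Ng_p-|H|),
\]
where $K_0\ge0$ is a constant and $\beta\ge0$ is integrable. Then $N(t)\le N(0)+\int_0^t\beta$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
Let $U=|H^\sharp|/g_p^\sharp$. For each $(y,v)$ and almost every $t$ we have $\partial_t(e^{K_0t}U)\le e^{K_0t}(\beta+K_0N)$. Integrating and taking the supremum gives
\[
e^{K_0t}N(t)\le Y(t):=N(0)+\int_0^te^{K_0t'}(\beta+K_0N)\dd t'.
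\]
Hence $(e^{-K_0t}Y)'\le\beta$, and the claim follows.
\end{proof}

\section{Carleman form and decomposition of the collision operator}\label{s.carleman}

In this section and the next we drop the index $n$. Write $v'=v+z$ and $v_*'=v+w$. Then
\[
z\perp w,\qquad v_*=v+z+w,\qquad|u|^2=|z|^2+|w|^2,\qquad\tan\tfrac\theta2=|z|/|w| .
\]
Carleman's change of variables \cite[Lemma~A.1]{Sil16} states that $\dd\sigma\dd v_*=4|u|^{-1}\delta_0(z\cdot w)\dd z\dd w$, where $\delta_0$ is the Dirac mass. For a function $G(z,w)$ we abbreviate
\begin{equation}\label{e.swap}
\iint G:=\int_{\R^3}\int_{z\in w^\perp}G\dd z\dd w=\int_{\R^3}\int_{w\in z^\perp}G\,\frac{|w|}{|z|}\dd w\dd z .
\end{equation}
Then $B\dd\sigma\dd v_*$ becomes the kernel $K=4B/(|u||w|)$. It depends only on $|z|$ and $|w|$, and
\begin{equation}\label{e.K}
K\approx_0\frac{\Phi(|w|)\,|w|^{2s}}{|z|\,(|z|+|w|/n)^{1+2s}}\,\one_{|z|\le|w|}\le\frac{\Phi(|w|)\,|w|^{2s}}{|z|^{2+2s}}\le\frac{|w|^{\gamma+2s}}{|z|^{2+2s}} .
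\end{equation}
The cancellation lemma \cite[Lemma~1]{ADVW00} states that $\int\!\!\int B\,[F(v_*')-F(v_*)]\dd\sigma\dd v_*=S*F$, where
\[
S(w)=2\pi\int_0^{\pi/2}\sin\theta\,b(\cos\theta)\Big[\frac{\Phi(|w|/\cos\frac\theta2)}{\cos^3\frac\theta2}-\Phi(|w|)\Big]\dd\theta .
\]
The bracket is $O(\theta^2\Phi(|w|))$, so $|S(w)|\lesssim_0\Phi(|w|)\le|w|^\gamma$. We obtain
\begin{equation}\label{e.Q}
Q(F,h)(v)=\iint K\,F(v+w)\,[h(v+z)-h(v)]+(S*F)(v)\,h(v).
\end{equation}
Since $K$ is even in $z$, the bracket may be replaced by $\frac12[h(v+z)+h(v-z)-2h(v)]$. With this reading, \eqref{e.Q} is the principal value that defines $Q$ when $n=\infty$.

Fix $v$, and let $\chi(z)=1$ if $\jap{v+z}\ge R/2$ and $\chi(z)=0$ otherwise. Note that $\chi=1$ for $|z|\le R/2$. We split $Q=\Qex+\Qreg$ and $\Qreg=\Qnear+\Qfar$, where
\begin{align*}
\Qex(F,h)&=\iint K\,(1-\chi)\,F(v+w)\,h(v+z),\\
\Qnear(F,h)&=\iint_{|z|\le r}K\,F(v+w)\,[h(v+z)-h(v)],\\
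\Qfar(F,h)&=\iint_{|z|>r}K\,F(v+w)\,[\chi\,h(v+z)-h(v)]+(S*F)\,h .
\end{align*}
In the exchange term $\Qex$ the second argument is evaluated at a small velocity. Its decay in $v$ must therefore come from the first argument.

\section{Estimates involving the Boltzmann kernel}\label{s.est}

This section proves the following a priori estimate. The number $n_0$ is fixed in Lemma~\ref{l.barrier}.

\begin{proposition}\label{p.main}
Let $n_0\le n<\infty$ and $p\ge P$, and let $k=0$ or $k\ge2$. Let $f\ge0$ solve \eqref{e.trunc} on $[0,t_1]$, with its derivatives in $(x,v)$ up to order $k$ continuous and $E=E_{k,p}[f]$ bounded. Put $M=E_{k,P}[f]$ if $k\in\{0,2\}$, and $M=E_{k-1,p+D}[f]$ if $k\ge3$. Then
\[
E(t)\le E(0)+C_{k,p}\int_0^t\lambda_\delta\,M\,E\dd t' .
\]
\end{proposition}

\subsection{Estimates for the weights}

\begin{lemma}\label{l.disp}
We have
\begin{align}
\int\jap{v_*}^{-4}\,\Omega(v_*)\dd v_*&\lesssim T^{-m}\le T^{-2s}\lambda,\label{e.d1}\\
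\int_{|w|\le1}\Omega(v+w)\big(T^{2s}|w|^{\gamma+2s}+|w|^\gamma\big)\dd w&\lesssim\lambda,\label{e.d2}\\
\int g_P(v+w)\big(T^{2s}|w|^{\gamma+2s}+|w|^\gamma\big)\dd w&\lesssim R^\alpha\lambda .\label{e.d3}
\end{align}
\end{lemma}

\begin{proof}
For $t\le1$, \eqref{e.d1} and \eqref{e.d2} follow from $\Omega\le1$ and $\gamma>-3$. Let $t\ge1$. By \eqref{e.omega} we may replace $\Omega$ by a translate of $\jap{t\,\cdot}^{-m}$. For radially nonincreasing $\psi\ge0$ and any $c\in\R^3$, the rearrangement inequality gives
\[
\int\jap{c-tw}^{-m}\psi(w)\dd w\le\int\jap{tw}^{-m}\psi(w)\dd w .
\]
With $\psi=\jap w^{-4}$ and $m<3$ this proves \eqref{e.d1}. With $\psi=|w|^\beta\one_{|w|\le1}$ and $\beta=\min\{\gamma+2s,0\}$, the right side is $O(t^{-m}+t^{-3-\beta})$, since $m\ne3+\beta$. This bounds the first term in \eqref{e.d2}. For the second term, use $|w|^\gamma\le T^{2s}|w|^{\gamma+2s}$ when $|w|\ge1/T$, and $\int_{|w|\le1/T}|w|^\gamma\dd w\lesssim T^{-3-\gamma}$.

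Finally,
\begin{equation}\label{e.wlarge}
|w|^\gamma\le|w|^{\gamma+2s}\lesssim R^\alpha\jap{v+w}^\alpha\qquad\text{for }|w|\ge1,
\end{equation}
so \eqref{e.d3} follows from \eqref{e.d1} and \eqref{e.d2}.
\end{proof}

Together with \eqref{e.K} and \eqref{e.scales}, the bound \eqref{e.d3} gives
\begin{equation}\label{e.near}
\iint_{|z|\le r}K\,g_P(v+w)\,\tau^2|z|^2\lesssim\tau^2r^{2-2s}\int g_P(v+w)\,|w|^{\gamma+2s}\dd w\lesssim\lambda_\delta .
\end{equation}

\begin{lemma}\label{l.plane}
Let $\Pi$ be a plane through the origin and let $0<\rho\le R^L/T$. Then
\[
\int_{z\in\Pi,\ |z|\ge\rho}\chi(z)\,\Omega(v+z)\,|z|^{-2-2s}\dd z\lesssim_0\rho^{-2s}\,\Omega(v).
\]
\end{lemma}

\begin{proof}
By linearity we may assume that $\mu$ is a point mass at $x_0$. Put $y=x-tv-x_0$ and $a_z=(R^{2L}+|y-tz|^2)^{1/2}$. Then $\Omega(v)=a_0^{-m}$ and $\chi(z)\Omega(v+z)\le2^{3L}a_z^{-m}$. The set where $a_z\ge a_0/2$ contributes $O(\rho^{-2s}a_0^{-m})$.

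On the remaining set, the triangle inequality gives $t|z|\ge a_0/2$. There we also have $a_z^{-m}\le a_0^{2+2s-m}a_z^{-2-2s}$, because $m\le2+2s$. Since $\int_\Pi a_z^{-2-2s}\dd z\lesssim_0t^{-2}R^{-2sL}$, this set contributes at most a constant times
\[
(t/a_0)^{2+2s}\,a_0^{2+2s-m}\,t^{-2}R^{-2sL}=(t/R^L)^{2s}a_0^{-m}\le\rho^{-2s}a_0^{-m}.\qedhere
\]
\end{proof}

\subsection{The barrier}

\begin{lemma}\label{l.ex}
There is $C_1=C_1(\gamma,s,c_b)$ such that, for all $n\le\infty$, $p\ge P\ge3\alpha+4$ and $h\ge0$,
\begin{equation}\label{e.ex}
\Qex(g_p,h)\le\Big(C_1\Phi(R)\int_{\jap{v_*}\le R^{1/2}}h(v_*)\dd v_*+C_p\,\lambda\,\norm h_P\Big)g_p .
\end{equation}
\end{lemma}

\begin{proof}
On the domain of integration, $\jap{v+z}<R/2$. Hence $R/2\le|z|\le3R/2$ and $|w|\ge|z|\ge R/2$. Conservation of energy gives $\jap{v+z}^2+\jap{v+w}^2\ge R^2$. So $\jap{v+w}\ge R/2$ and $|w|\le3\jap{v+w}$.

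If in addition $R\ge16$ and $\jap{v+z}\le R^{1/2}$, then $\jap{v+w}\ge R$. Indeed, since $z\perp w$,
\[
|v+w|^2-|v|^2=|w|^2+2(v+z)\cdot w\ge|w|\,(|w|-2R^{1/2})\ge0 .
\]
Put $\vartheta(v+z)=1$ in this case, and $\vartheta(v+z)=2^p$ otherwise.

By \eqref{e.K} and the bound $\Phi(|w|)\lesssim_0\Phi(R)(|w|/R)^{\gamma_+}$,
\[
\frac{|w|}{|z|}K\lesssim_0\Phi(R)\,R^{2s}\Big(\frac{\jap{v+w}}R\Big)^{\gamma_++7}|w|^{-2-2s}.
\]
Since $p\ge\gamma_++7$, it follows that
\[
\frac{|w|}{|z|}K\,g_p(v+w)\lesssim_0\vartheta(v+z)\,\Phi(R)\,R^{2s-p}\,\Omega(v+w)\,|w|^{-2-2s}.
\]
We use the second form in \eqref{e.swap} and apply Lemma~\ref{l.plane} on the plane $z^\perp$, with $\rho=\ell/2$. By \eqref{e.scales},
\[
\Qex(g_p,h)\lesssim_0\Phi(R)\,(1+T^{2s}R^{-\alpha})\,g_p(v)\int_{\jap{v_*}<R/2}\vartheta(v_*)\,h(v_*)\dd v_* .
\]
Now $\Phi(R)\le R^\alpha$, and $R^\alpha\lesssim\jap{v_*}^{2\alpha}$ wherever $\vartheta\ne1$. Thus everything except the first term of \eqref{e.ex} is at most $C_pT^{2s}g_p\int\jap{v_*}^{2\alpha}h\dd v_*$. We conclude with \eqref{e.d1}.
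\end{proof}

\begin{lemma}\label{l.barrier}
There are $P\ge3\alpha+4$ and $n_0$, depending only on $\gamma,s,c_b$, such that for all $n\ge n_0$, $p\ge P$ and $f\ge0$,
\[
\Qreg(f,g_p)+\Qex(g_p,f)\le C_p\,\lambda\,\norm f_P\,g_p .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l.ex} it suffices to prove that $\int f(v+w)\Theta(w)\dd w\le C_p\lambda\norm f_P$, where
\[
\Theta(w)=\int_{w^\perp}K\Big[\chi\,\frac{g_p(v+z)}{g_p(v)}-1\Big]\dd z+S(w)+C_1\Phi(R)\,\one_{\jap{v+w}\le R^{1/2}} .
\]
Let $R_0=R_0(p)\ge16$ be a large constant. Call $w$ \emph{good} if
\[
R\ge R_0,\qquad R^\alpha\ge T^{2s},\qquad\jap{v+w}\le R^{1/2}.
\]

\emph{Step 1: $w$ is not good.} We use symmetry and \eqref{e.local} for $|z|\le\ell/2$, and Lemma~\ref{l.plane} for $|z|>\ell/2$. This gives
\[
\Theta(w)\lesssim\ell^{-2s}|w|^{\gamma+2s}+|w|^\gamma+R^\alpha .
\]
Since $w$ is not good, $R^\alpha\lesssim T^{2s}\jap{v+w}^{2\alpha}$. By \eqref{e.scales}, $\ell^{-2s}\le\min\{T^{2s},\,1+T^{2s}R^{-\alpha}\}$. With \eqref{e.wlarge} we obtain
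\[
\Theta(w)\lesssim T^{2s}\jap{v+w}^{3\alpha}+\one_{|w|\le1}\big(T^{2s}|w|^{\gamma+2s}+|w|^\gamma\big).
\]
By \eqref{e.d1} and \eqref{e.d2}, the contribution of these $w$ is at most $C_p\lambda\norm f_P$.

\emph{Step 2: $w$ is good.} We show that $\Theta(w)\le0$. Here $R/2\le|w|\le2R$ and $t\le R^{L-2}$. Let $z\perp w$ with $|z|\le|w|$. Then $|v\cdot z|=|(v+w)\cdot z|\le R^{1/2}|z|$. We have
\[
\jap{v+z}^2=(R^2+|z|^2)(1+\eta_1),\qquad\eta_1=\frac{2v\cdot z}{R^2+|z|^2}.
\]
For any $y$, Bernoulli's inequality gives
\[
a(y-tz,v+z)^2\ge a(y,v)^2(1+\eta_2),\qquad\eta_2=\frac{2LR^{2L-2}\,v\cdot z-2t\,y\cdot z}{a(y,v)^2}.
\]
Both $\eta_i$ are odd in $z$, and $|\eta_i|\lesssim_0R^{-3/2}|z|$. In particular $|\eta_i|\le\frac12$ if $R_0$ is large. When we average $(1+\eta_1)^{-p/2}(1+\eta_2)^{-m/2}$ over $\pm z$, the first order terms cancel. After integration against $\mu$ we get
\[
\frac{g_p(v+z)+g_p(v-z)}{2g_p(v)}\le\Big(1+\frac{|z|^2}{R^2}\Big)^{-p/2}+C_p\frac{|z|^2}{R^3}.
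\]
Moreover $\int_{w^\perp}K|z|^2\dd z\lesssim_0\Phi(R)R^2$ and $|S(w)|\lesssim_0\Phi(R)$. Therefore, with $C_2=C_2(\gamma,s,c_b)$,
\[
\Theta(w)\le-\int_{w^\perp}K\Big[1-\Big(1+\frac{|z|^2}{R^2}\Big)^{-p/2}\Big]\dd z+\Big(C_2+\frac{C_p}R\Big)\Phi(R).
\]
Let $0<\theta_0\le\frac14$, $n\ge1/\theta_0$ and $p\ge2\theta_0^{-2}$. The bracket is nonnegative. On the annulus $\theta_0R\le|z|\le2\theta_0R$ it is at least $\frac12$, and there $K\gtrsim_0\Phi(R)R^{2s}|z|^{-2-2s}$ by \eqref{e.K}. So the integral is at least $c_2\theta_0^{-2s}\Phi(R)$, with $c_2=c_2(\gamma,s,c_b)>0$.

Fix $\theta_0$ so that $c_2\theta_0^{-2s}\ge C_2+1$. Set $n_0=\lceil1/\theta_0\rceil$ and $P=\max\{2\theta_0^{-2},3\alpha+4\}$. Finally take $R_0\ge C_p$. Then $\Theta(w)\le0$.
\end{proof}

\subsection{Estimates for the top order}

\begin{lemma}\label{l.top}
Let $n_0\le n<\infty$, $p\ge P$ and $f\ge0$. Let $H$ be continuous and tensor valued, with $N=\norm H_p<\infty$. At a point where $H\ne0$, put $e=H/|H|$, $\xi=Ng_p\,e$ and
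\[
\cD=\iint_{|z|\le r}K\,f(v+w)\,|H(v+z)-\xi|^2 .
\]
Then, at this point,
\[
e\cdot\Qreg(f,H)+|\Qex(H,f)|\le C_p\lambda_\delta\norm f_PNg_p-\frac{\cD}{2Ng_p}+\nu_f\,(Ng_p-|H|).
\]
\end{lemma}

\begin{proof}
Write $g=g_p(v)$, $g'=g_p(v+z)$ and $H'=H(v+z)$. For $n<\infty$ we have $\Qreg(f,h)=\iint K\chi f(v+w)h(v+z)-\nu_fh$. Hence
\[
e\cdot\Qreg(f,H)=N\Qreg(f,g_p)+\iint K\chi\,f(v+w)\,[e\cdot H'-Ng']+\nu_f\,(Ng-|H|).
\]
The bracket is nonpositive, so we may discard the region $|z|>r$. For $|z|\le r$ we expand $|H'-\xi|^2$ and use $|H'|\le Ng'$. This gives
\[
e\cdot H'-Ng'\le\frac{N^2(g'-g)^2-|H'-\xi|^2}{2Ng}.
\]
By \eqref{e.local}, $|g'-g|\lesssim\tau|z|g$. So \eqref{e.near} bounds the contribution of $(g'-g)^2$ by $C_p\lambda_\delta\norm f_PNg$. Since $|\Qex(H,f)|\le N\Qex(g_p,f)$, Lemma~\ref{l.barrier} finishes the proof.
\end{proof}

\subsection{Penultimate order terms}

\begin{lemma}\label{l.pen}
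Let $n<\infty$. Let $f\ge0$ be $C^2$, let $h$ be $C^1$ and tensor valued, and let $\xi$ be any constant tensor of the same type as $Zh$. Then
\[
|\Qnear(Zf,h)|^2\lesssim\lambda_\delta\,(\norm f_P+\norm{Z^2f}_P)\iint_{|z|\le r}K\,f(v+w)\,|Zh(v+z)-\xi|^2 .
\]
\end{lemma}

\begin{proof}
Put $d(z)=|Zh(v+z)-\xi|$. Since $\nabla_v$ is a combination of the fields $Z$ with coefficients of size at most $\tau$,
\begin{align*}
|h(v+z)+h(v-z)-2h(v)|&=\Big|\int_0^1z\cdot[\nabla_vh(v+\eta z)-\nabla_vh(v-\eta z)]\dd\eta\Big|\\
&\lesssim\tau|z|\int_{-1}^1d(\eta z)\dd\eta .
\end{align*}
Fix $w$, and put $\rho_0=\min\{r,|w|\}$, $\zeta=|w|/n$, $W=\Phi(|w|)|w|^{2s}$ and $\mathsf k(\rho)=\rho^{-1}(\rho+\zeta)^{-1-2s}$. By \eqref{e.K}, $K\approx W\mathsf k(|z|)$ for $|z|\le\rho_0$. Polar coordinates in $w^\perp$ and Fubini's theorem give
\begin{align*}
X(w):=\Big|\int_{|z|\le r}K\,[h(v+z)-h(v)]\dd z\Big|
&\lesssim\tau W\int_{|z|\le\rho_0}\frac{d(z)}{|z|}\int_{|z|}^{\rho_0}(\rho+\zeta)^{-1-2s}\dd\rho\dd z\\
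&\lesssim\tau W\int_{|z|\le\rho_0}d(z)\,\mathsf k(|z|)\min\{\rho_0,|z|+\zeta\}\dd z .
\end{align*}
Since $\min\{\rho_0,\rho+\zeta\}^2\le\rho_0^{1-s}(\rho+\zeta)^{1+s}$, we have
\[
\int_{|z|\le\rho_0}\mathsf k(|z|)\min\{\rho_0,|z|+\zeta\}^2\dd z\le2\pi\rho_0^{1-s}\int_0^{\rho_0}\rho^{-s}\dd\rho\lesssim r^{2-2s}.
\]
The Cauchy--Schwarz inequality in $z$ now yields
\[
X(w)^2\lesssim\tau^2r^{2-2s}|w|^{\gamma+2s}\int_{|z|\le r}K\,d(z)^2\dd z .
\]
Finally, $|\Qnear(Zf,h)|\le\int|Zf(v+w)|X(w)\dd w$. Insert \eqref{e.glaeser}, apply the Cauchy--Schwarz inequality in $w$, and use the second inequality in \eqref{e.near}.
\end{proof}

\subsection{Lower order terms}

\begin{lemma}\label{l.bil}
For $n\le\infty$ and $p\ge P$,
\begin{align}
\norm{\Qnear(F,h)}_p&\lesssim\lambda_\delta\norm F_P\norm{Z^2h}_p,\label{e.b1}\\
\norm{\Qfar(F,h)}_p&\lesssim\lambda_\delta\norm F_P\norm h_{p+D},\label{e.b2}\\
\norm{\Qex(F,h)}_p&\lesssim\lambda\,\norm F_{p+D}\norm h_P .\label{e.b3}
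\end{align}
The last two bounds also hold with absolute values on each term of the integrands.
\end{lemma}

\begin{proof}
For $|z|\le r$, \eqref{e.local} bounds the second difference of $h$ by $C\tau^2|z|^2\norm{Z^2h}_pg_p(v)$. So \eqref{e.b1} follows from \eqref{e.near}. By Lemma~\ref{l.plane} with $\rho=r$,
\[
|\Qfar(F,h)|\lesssim\norm F_P\norm h_{p+D}\,g_{p+D}(v)\int g_P(v+w)\big(r^{-2s}|w|^{\gamma+2s}+|w|^\gamma\big)\dd w .
\]
By \eqref{e.scales} and \eqref{e.d3} the integral is $O(R^D\lambda_\delta)$, which proves \eqref{e.b2}. For \eqref{e.b3}, apply Lemma~\ref{l.ex} with exponent $p+D$, and use $\Phi(R)\le R^D$ and \eqref{e.d1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
The frequency $\nu_f$ is bounded on $[0,t_1]$, so its supremum can serve as $K_0$ in Lemma~\ref{l.max}. Apply Lemmas~\ref{l.top} and~\ref{l.max} with $H=f$ and exponent $p'=p+kD$. This gives
\begin{equation}\label{e.zero}
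\norm{f(t)}_{p'}\le\norm{f(0)}_{p'}+C\int_0^t\lambda_\delta\norm f_P\norm f_{p'}\dd t' ,
\end{equation}
which settles the case $k=0$.

Let $k\ge2$, $H=Z^kf$ and $N=\norm H_p$. By Lemma~\ref{l.interp},
\[
\norm{Z^jf}_{p+(k-j)D}\lesssim E\quad(j\le k),\qquad\norm{Z^jf}_P\lesssim M\quad(j\le\max\{2,k-1\}).
\]
If $k\ge3$, then also $\norm{Z^jf}_{p+D}\lesssim M$ for $j\le k-1$. At a point where $H\ne0$, we take the inner product of \eqref{e.diff} with $e=H/|H|$ and estimate the terms in four groups.

\emph{(i) The terms $\Qreg(f,H)$ and $\Qex(H,f)$.} By Lemma~\ref{l.top} they contribute at most
\[
C\lambda_\delta MEg_p-\frac{\cD}{2Ng_p}+K_0(Ng_p-|H|).
\]

\emph{(ii) The terms $\Qex(f,H)$ and $\Qreg(H,f)$.} By Lemma~\ref{l.bil} they are bounded by
\[
C\lambda_\delta\norm H_P\big(\norm f_{p+D}+\norm{Z^2f}_p\big)g_p\lesssim\lambda_\delta MEg_p .
\]
Here $\norm H_P$ supplies the factor $M$ when $k=2$, and the factor $E$ when $k\ge3$.

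\emph{(iii) The term $\mathcal Q_1$.} Apply Lemma~\ref{l.pen} with $h=Z^{k-1}f$ and $\xi=Ng_pe$. The near part is at most
\[
C(\lambda_\delta M\cD)^{1/2}\le\frac{\cD}{2Ng_p}+C'\lambda_\delta MNg_p .
\]
The first term on the right is cancelled by (i). The far and exchange parts are bounded by
\[
C\lambda_\delta\big(\norm{Zf}_P\norm{Z^{k-1}f}_{p+D}+\norm{Zf}_{p+D}\norm{Z^{k-1}f}_P\big)g_p\lesssim\lambda_\delta MEg_p .
\]

\emph{(iv) The terms $\mathcal Q_j$ with $2\le j\le k-1$.} These occur only for $k\ge3$. By Lemma~\ref{l.bil} they are bounded by
\[
C\lambda_\delta\norm{Z^jf}_{p+D}\big(\norm{Z^{k-j}f}_{p+D}+\norm{Z^{k-j+2}f}_p\big)g_p\lesssim\lambda_\delta MEg_p .
\]

Lemma~\ref{l.max} now gives $N(t)\le N(0)+C\int_0^t\lambda_\delta ME\dd t'$. Adding \eqref{e.zero} completes the proof.
\end{proof}

\section{Local existence and the bootstrap}\label{s.local}

\begin{lemma}\label{l.local}
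Let $n<\infty$, $k\ge0$ and $p\ge P$. Let $\fin\ge0$ be $C^k$ with $E_{k,p}[\fin]<\infty$. Then \eqref{e.trunc} has a unique local solution with continuous derivatives in $(x,v)$ up to order $k$ and with $E_{k,p}$ bounded. It is nonnegative, $E_{k,p}$ is continuous in time, and the solution continues as long as $E_{k,p}$ stays bounded.
\end{lemma}

\begin{proof}
Conservation of energy gives $\jap{v'}\jap{v_*'}\ge\jap v$. Also $a(y,v)\lesssim T\jap z^La(y-tz,v+z)$, so that $\Omega(v')\lesssim T^3\jap u^{3L}\Omega(v)$. Since $\Omega\le1$ and $\jap u^{3L}B_n$ is integrable, both the gain term $Q_n^+(F,h)$ and the loss term $\nu_Fh$ have norm $\norm\cdot_p$ at most $C_nT^3\norm F_p\norm h_p$. By the Leibniz rule and Lemma~\ref{l.interp}, $Q_n$ is then a bounded bilinear map for the norm $E_{k,p}$, locally uniformly in time.

Picard iteration for $f^\sharp(t)=\fin+\int_0^tQ_n(f,f)^\sharp\dd t'$ gives every claim except positivity. For positivity, solve $(\partial_t+v\cdot\nabla_x)f=Q_n^+(|f|,|f|)-\nu_ff$ in the same way, with $k=0$. An integrating factor shows that this solution is nonnegative. It therefore solves \eqref{e.trunc}, and by uniqueness it is the solution found above.
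\end{proof}

\begin{proposition}\label{p.boot}
There are $c_0,C>0$, depending only on $\gamma,s,c_b,m$, such that the following holds. Let $k\in\{0,2\}$, $t_*\in(0,\infty]$ and $\fin\ge0$ satisfy
\begin{equation}\label{e.small}
E_{k,q}[\fin]\le\eps,\qquad\eps\,\delta^{-2s}\Lambda(t_*)\le c_0 .
\end{equation}
For $n_0\le n<\infty$, let $f_n$ solve \eqref{e.trunc} with datum the mollification of $\fin$ at scale $1/n$. Then $f_n$ exists on $[0,t_*)$, and $E_{k,q}[f_n]\le C\eps$ there.

If $k=2$ and $E_{k',p}[\fin]<\infty$ for all $k'$ and $p$, then each $E_{k',p}[f_n]$ is bounded uniformly in $n$ and $t<t_*$.
\end{proposition}

\begin{proof}
The weights vary slowly, so the mollified datum satisfies $E_{k,q}\le C_0\eps$. Assume that $E_{k,q}[f_n]\le3C_0\eps$ on $[0,t]$. Since $M\le E_{k,q}$, Proposition~\ref{p.main} gives $E_{k,q}[f_n(t)]\le C_0\eps+Cc_0\eps$. This is at most $2C_0\eps$ if $c_0$ is small. The first claim follows by continuity and Lemma~\ref{l.local}.

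For the second claim, Proposition~\ref{p.main} and Gr\"onwall's inequality bound $E_{2,p}$ for every $p\ge P$, because $M=E_{2,P}$ is already bounded and $\lambda_\delta$ is integrable on $[0,t_*)$. The same argument bounds $E_{k',p}$ for every $p$, by induction on $k'\ge3$. By Lemma~\ref{l.local}, these norms stay finite on all of $[0,t_*)$, which justifies the estimates.
\end{proof}

\section{Putting everything together}\label{s.put}

\begin{theorem}\label{t.life}
Let $\gamma>-3$ and $s\in(0,1)$, and let $m$ satisfy \eqref{e.m}. Let $0\le\fin\in W^{2,\infty}$ satisfy \eqref{e.small} with $k=2$. Then \eqref{e.boltz} has a unique classical solution on $[0,t_*)$. It satisfies
\begin{equation}\label{e.life}
E_{2,q}[f(t)]\lesssim\eps,\qquad\norm{Q(f,f)(t)}_q\lesssim\eps^2\lambda_\delta(t).
\end{equation}
If all the norms $E_{k,p}[\fin]$ are finite, then $f\in C^\infty$ and all the norms $E_{k,p}[f(t)]$ are bounded on $[0,t_*)$.
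\end{theorem}

\begin{proof}
\emph{Existence.} By Proposition~\ref{p.boot} and Lemma~\ref{l.bil}, the functions $f_n$ satisfy \eqref{e.life} with $Q_n$ in place of $Q$. So their profiles are locally uniformly Lipschitz in $t$ and bounded in $W^{2,\infty}_{y,v}$. A subsequence converges locally uniformly, together with its first derivatives in $(y,v)$. The limit $f^\sharp$ is nonnegative and obeys the first bound in \eqref{e.life}.

Restore the index $n$ on $K$ and $S$. We have $K_n\uparrow K_\infty$ and $S_n\to S_\infty$ pointwise, with $|S_n(w)|\lesssim|w|^\gamma$. On compact time intervals, the second differences of $f_n$ in $v$ are $O(\min\{1,|z|^2\})$, and $f_n\lesssim\jap v^{-q}$. Dominated convergence in \eqref{e.Q} shows that $Q_n(f_n,f_n)\to Q(f,f)$ pointwise, and also that $Q(f,f)$ is continuous. Hence $f^\sharp(t)=\fin+\int_0^tQ(f,f)^\sharp\dd t'$. Thus $f$ is a classical solution, and \eqref{e.life} holds.

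The higher order bounds of Proposition~\ref{p.boot} also pass to the limit. Smoothness in time then follows by differentiating the equation and using Lemma~\ref{l.bil}.

\emph{Uniqueness.} Let $f$ and $\tilde f$ be classical solutions on $[0,t_1]$ with the same datum. We use the norms with $m=0$ and $\delta=1$, so that $g_p=\jap v^{-p}$. This is allowed because $P$ does not depend on $m$. Constants may now depend on $t_1$, $f$ and $\tilde f$, but not on $n$. For $n_0\le n<\infty$, the difference $h=f-\tilde f$ solves
\[
(\partial_t+v\cdot\nabla_x)h=\Qreg_n(\tilde f,h)+\Qex_n(h,\tilde f)+\Qreg_n(h,f)+\Qex_n(f,h)+\mathcal E_n ,
\]
where $\mathcal E_n=(Q-Q_n)(f,f)-(Q-Q_n)(\tilde f,\tilde f)$.

We claim that $\sup_{t\le t_1}\norm{\mathcal E_n}_P\to0$. Since $q\ge P+1+D$, Lemma~\ref{l.bil} bounds $\norm{\mathcal E_n}_{P+1}$ uniformly in $n$. So it suffices to consider $|v|\le R_1$ for fixed $R_1$. There, uniformly in $t$ and $x$,
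\[
|\mathcal E_n|\le C_{R_1}\int\jap w^{-q}\Big(\int_{w^\perp}(K_\infty-K_n)\min\{1,|z|^2\}\dd z+|S_\infty-S_n|(w)\Big)\dd w .
\]
The right side tends to zero by dominated convergence, which proves the claim.

Let $N=\norm h_P$. We apply Lemma~\ref{l.top} to the first two terms of the equation for $h$, and Lemma~\ref{l.bil} to the next two. Lemma~\ref{l.max} then gives
\[
N(t)\le C\int_0^tN\dd t'+t_1\sup_{t\le t_1}\norm{\mathcal E_n}_P .
\]
Letting $n\to\infty$ and using Gr\"onwall's inequality, we get $N=0$.
\end{proof}

\section{Proofs of the main theorems}\label{s.proofs}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Take $\delta=(\eps/A)^{1/2}$. Since $q\ge2D+3L$, \eqref{e.data} and \eqref{e.omega} give $E_{2,q}[\fin]\le2\eps$. We have $\eps\delta^{-2s}=\eps^{1-s}A^s$. Moreover $\int_t^\infty\lambda\lesssim(1+t)^{-\kappa}$, because $m>1+2s$ and $\gamma>-2$. So Theorem~\ref{t.life} applies with $t_*=\infty$ when $\eps_0$ is small.

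The first bound in \eqref{e.life} and \eqref{e.omega} give the bounds on $f^\sharp$ and $\nabla^2f^\sharp$. Since $\partial_tf^\sharp=Q(f,f)^\sharp$, the second bound in \eqref{e.life} gives \eqref{e.scatter}. The last assertion follows from the last assertion of Theorem~\ref{t.life} and \eqref{e.omega}.
\end{proof}

To define weak solutions, put $\mathcal A_n\psi(v,v_*)=\int_{\Sp}B_n\,[\psi(v')-\psi(v)]\dd\sigma$, where the azimuthal integral is taken first. The vector $v'-v$ has length $|u|\sin\frac\theta2$ and azimuthal mean $-u\sin^2\frac\theta2$. So the azimuthal mean of $\psi(v')-\psi(v)$ is at most
\begin{equation}\label{e.azim}
\theta^2\big(|u|\,\norm{\nabla\psi}_{L^\infty}+|u|^2\norm{\nabla^2\psi}_{L^\infty}\big)
\end{equation}
in absolute value. Hence $|\mathcal A_n\psi|\lesssim|u|^\gamma\jap u^2\norm\psi_{W^{2,\infty}}$, and $\mathcal A_n\psi\to\mathcal A_\infty\psi$ for $u\ne0$. We call $f$ a \emph{weak solution} if, for all $\phi\in C_c^\infty([0,\infty)\times\R^6)$,
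\begin{multline}\label{e.weak}
\int f\,(\partial_t+v\cdot\nabla_x)\phi\dd v\dd x\dd t+\int\fin\,\phi(0)\dd v\dd x\\
+\int f(v)f(v_*)\,\mathcal A_\infty\phi\dd v_*\dd v\dd x\dd t=0 .
\end{multline}

\begin{proof}[Proof of Theorem~\ref{t.weak}]
Proposition~\ref{p.boot} with $k=0$ and $\delta=1$ gives global solutions $f_n\ge0$ of \eqref{e.trunc} with $\norm{f_n}_q\lesssim\eps$. By the pre-post collisional change of variables, they satisfy \eqref{e.weak} with $\mathcal A_n$ and the mollified datum. Along a subsequence, $f_n\rightharpoonup f$ weakly-$*$ in $L^\infty$.

\emph{Passage to the limit.} We use the averaging lemma \cite{DL89,DLM91} in the following form. If $f_n$ is bounded in $L^2_{\rm loc}$ and $(\partial_t+v\cdot\nabla_x)f_n$ is bounded in $L^2_{\rm loc}((0,\infty)\times\R^3_x;H^{-4}(\R^3_v))$, then $\int f_n\psi\dd v$ is relatively compact in $L^2_{\rm loc}$ for each $\psi\in C_c^\infty(\R^3)$. The hypothesis holds by our bound on $\mathcal A_n$, since $H^4(\R^3)\subset W^{2,\infty}(\R^3)$.

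Testing against products $\psi_1(v)\psi_2(v_*)$, we conclude that $f_n(v)f_n(v_*)\rightharpoonup f(v)f(v_*)$ weakly-$*$ in $L^\infty$. These products stay bounded after multiplication by $\jap v^q\jap{v_*}^q$. Also $\jap v^{-q}\jap{v_*}^{-q}\mathcal A_n\phi$ converges in $L^1$, by dominated convergence. So $f$ satisfies \eqref{e.weak}.

\emph{Scattering.} Let $\varphi\in C_c^\infty(\R^6)$ and $\psi(v)=\varphi(x-tv,v)$. Then
\[
\frac{\mathrm d}{\mathrm dt}\int f_n^\sharp\varphi\dd y\dd v=\int f_n(v)f_n(v_*)\,B_n\,[\psi(v')-\psi(v)]\dd\sigma\dd v_*\dd v\dd x .
\]
We split the collisions according to whether $|v'-v|\le1/(2T)$.

Consider first those with $|v'-v|\le1/(2T)$. They have $\theta\lesssim\min\{1,(T|u|)^{-1}\}$, and $|\nabla^j\psi|\le C_\varphi T^j$. By \eqref{e.azim}, their $\sigma$-integral is at most $C_\varphi(|u|^\gamma+T^{2s}|u|^{\gamma+2s})$. The same bound holds for the term containing $\psi(v)$ in the remaining collisions. Both contributions vanish unless $(x-tv,v)$ is within distance one of the support of $\varphi$. By \eqref{e.d3}, they total at most $C_\varphi\eps^2\lambda$.

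The term containing $\psi(v')$ is left. After the pre-post collisional change of variables it equals
\[
\int\psi(v)\Big(\iint_{|z|>1/(2T)}K_n\,f_n(v+w)f_n(v+z)\Big)\dd v\dd x .
\]
Since $r\le1/(2T)$, this is at most $C_\varphi\eps^2\lambda$ in absolute value, by \eqref{e.b2} and \eqref{e.b3}.

We have shown that $|\frac{\mathrm d}{\mathrm dt}\int f_n^\sharp\varphi|\le C_\varphi\eps^2\lambda$, uniformly in $n$. So $f^\sharp$ has a weakly-$*$ continuous representative, which converges as $t\to\infty$ at the stated rate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
Let $\omega=\jap x^{-m}$. In case (a) take any $m\in(1+2s,\min\{3,2+2s\})$; then $\lambda\approx T^{-3-\gamma}$. In case (b) take $m=1+2s$; then $\lambda\approx T^{-1}$. In both cases \eqref{e.m} holds, $E_{2,q}[f_0]<\infty$ and $\Lambda(\infty)=\infty$. Constants may now depend on $f_0$. Let $F=f_0(x-tv,v)$ and $I(t)=Q(F,F)(t,0,0)$.

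\emph{Step 1: the quadratic term.} We claim that there is $c_1>0$ with
\begin{equation}\label{e.quad}
\Big|\int_0^tI\dd t'\Big|\ge c_1\Lambda(t)-C\qquad\text{for all }t\ge0 .
\end{equation}
By Lemma~\ref{l.bil}, $I$ is locally bounded, so it suffices to estimate $I(t)$ for $t\ge3$. Put $\phi(v)=f_0(-tv,v)$.

In case (a), $\phi(0)=0$, and $\phi\gtrsim1$ for $1/t\le|v|\le3/t$. By \eqref{e.Q} and \eqref{e.K},
\[
I(t)=\iint K\phi(w)\phi(z)\gtrsim\int_{2/t\le|w|\le3/t}\int_{1/t\le|z|\le2/t}\frac{|w|^{\gamma+2s}}{|z|^{2+2s}}\dd z\dd w\approx t^{-3-\gamma}.
\]

In case (b), $\phi\le\phi(0)=1$. So the first term of \eqref{e.Q} has a nonpositive integrand. On the region $1\le|w|\le2$, $1/t\le|z|\le2/t$, we have $\phi(w)\gtrsim t^{-m}$ and $\phi(z)\le2^{-m/2}$. This region contributes at most $-ct^{2s-m}=-c/t$. For $0<\beta<\min\{2s,2+\gamma\}$, the second term of \eqref{e.Q} satisfies
\[
|(S*\phi)(0)|\lesssim\int|w|^\gamma|tw|^{-1-\beta}e^{-|w|^2}\dd w\lesssim t^{-1-\beta},
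\]
which is integrable in time. This proves \eqref{e.quad} in both cases.

\emph{Step 2: the remainder.} Let $\eta\in(0,1)$ be small, and define $t_\eps$ by $\eps\Lambda(t_\eps)=\eta$. By Theorem~\ref{t.life} with $\delta=1$, the solution exists beyond $t_\eps$. On $[0,t_\eps]$, the difference $h=f-\eps F$ satisfies $\norm h_q\lesssim\eps\eta$. The Hessians of $f^\sharp$ and $h^\sharp$ are bounded by $C\eps g_q^\sharp$.

Now apply Lemma~\ref{l.bil} with $p=P$ and $\delta=\eta^{1/2}$. For this $\delta$ we have $\lambda_\delta=\eta^{-s}\lambda$ and $\norm{Z^2f}_q+\norm{Z^2h}_q\lesssim\eps\eta$. Therefore
\[
|Q(f,f)-\eps^2Q(F,F)|=|Q(h,f)+Q(\eps F,h)|\lesssim\eta^{1-s}\eps^2\lambda .
\]
Integrate along the trajectory $x=v=0$ and use \eqref{e.quad}. We find
\[
|h^\sharp(t_\eps,0,0)|\ge c_1\eta\,\eps-C\eps^2-C\eta^{2-s}\eps .
\]
Fix $\eta$ so that $C\eta^{1-s}\le c_1/4$. Then the right side is at least $c_1\eta\eps/2$ for small $\eps$. The stated size of $t_\eps$ follows from $\Lambda(t_\eps)=\eta/\eps$.
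\end{proof}

\end{document}
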